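# The GW Approximation for the Dense Electron Gas: Quasi-Electrons and Plasmon Satellites

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the ground state of $N$ electrons on a fixed torus with the unscaled Coulomb interaction. We prove that, as $N\to\infty$, the frequency-dependent self-energy near the Fermi surface is given to leading order beyond exchange by the GW approximation. This determines the first correction to the one-particle spectral function, which contains the plasmon satellite and the Quinn–Ferrell damping.

## 1 Introduction

The theory of Bohm and Pines [1] describes a dense electron gas by two kinds of excitations: plasmons, and electrons dressed by a screening cloud. Within this random phase approximation (RPA), the ground state energy was computed by Gell-Mann and Brueckner [2] and by Sawada [3]. The dressed electrons were treated by Quinn and Ferrell [4], who found their lifetime, and by Hedin [5], who wrote the self-energy as the product of the Green's function $G$ and the screened interaction $W$. Lundqvist [6] showed that this formula predicts satellites in the one-particle spectrum, due to the emission of a plasmon. The GW approximation has since become the standard method for computing electronic spectra, but its derivation is a formal resummation of diagrams.

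Rigorous work has concentrated on the energy. After the correlation inequalities of Bach [7] and Graf and Solovej [8], the RPA correlation energy was derived in the mean-field regime, where the potential is multiplied by $k_F^{-1}$ [9, 10, 11]. Christiansen, Hainzl and Nam [12] treated the Coulomb potential in that regime and extended the lower bound to couplings $k_F^{-\beta}$ with $\beta>11/12$. For smooth potentials an upper bound is known in the thermodynamic limit [13].

Less is known about excitations. The momentum distribution has been computed in mean-field trial states [14], and the $GW_0$ equations for molecules have been studied as equations in their own right [15]. Plasmons have been identified in effective bosonic Hamiltonians by Benedikter [16] and, for the unscaled Coulomb potential, by Christiansen, Hainzl and Nam [17]. The latter paper asks for an understanding of these excitations from first principles. A theory of dressed electrons is listed as an open problem in the second paper of [10].

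In the present paper we work with the microscopic Hamiltonian underlying [17], with no weakening of the interaction, and with its true ground state. We prove that an electron added to or removed from this state couples to plasmons and screened pairs as the GW approximation predicts. We know of no earlier rigorous asymptotics for the frequency-dependent self-energy of the Coulomb gas.

## 2 Derivation of the GW Formula

We first define the self-energy, and then recall the formal argument that we will make rigorous.

We consider $N$ spinless fermions on the torus $[0,2\pi]^3$, with

$$H_N=\sum_{i}(-\Delta_i)+\sum_{i<j}V_C(x_i-x_j),\qquad V_C(x)=\frac{1}{(2\pi)^3}\sum_{k\in\mathbb Z^3\setminus\{0\}}\frac{g_0}{|k|^2}e^{ik\cdot x}.$$

The coupling $g_0>0$ is fixed, $k_F\to\infty$, and $N$ is any integer with $|N-\frac{4\pi}3k_F^3|\le C_0k_F^2$.

We measure lengths in units of $1/k_F$ and energies in units of $2k_F^2$. The torus then has side $L=2\pi k_F$ and volume $\Omega=L^3$. With $\psi(x)=\Omega^{-1/2}\sum_pe^{ip\cdot x}c_p$, the Hamiltonian becomes

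$$H=\sum_p\tfrac12|p|^2c_p^*c_p+V,\qquad V=\tfrac12\iint v(x-y)\psi^*(x)\psi^*(y)\psi(y)\psi(x)\,dx\,dy.$$

Here $v(x)=\Omega^{-1}\sum_kv_ke^{ik\cdot x}$, with $v_0=0$ and

$$v_k=\frac{h^2}{|k|^2},\qquad h=\sqrt{\frac{g_0}{2k_F}}.$$

Thus $h\to0$ and $L\asymp h^{-2}$. Both the inverse screening length and the plasma frequency are of order $h$.

### 2.1 The Self-Energy

Let $\Psi$ be a normalized $N$-particle ground state, with energy $\mathcal E_N$ and expectation $\langle\cdot\rangle$. We put

$$\mathcal H=H-\mathcal E_N-\tfrac12(\hat N-N),\qquad e_p=\tfrac12(|p|^2-1),\qquad n_p=\langle c_p^*c_p\rangle.$$

The Fermi state fills $B_F=\{|p|\le1\}$. Its expectation is $\langle\cdot\rangle_0$, and colons denote normal ordering with respect to it.

For $\operatorname{Im}z>0$, the Green's function, the spectral function $A_p$ (a probability measure) and the self-energy are defined by

$$G(p,z)=\langle c_p(z-\mathcal H)^{-1}c_p^*\rangle+\langle c_p^*(z+\mathcal H)^{-1}c_p\rangle=\int\frac{dA_p(\omega)}{z-\omega}=\frac1{z-e_p-\Sigma(p,z)}.$$

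The Hartree–Fock self-energy and energy are

$$\Sigma_p^x=-\Omega^{-1}\sum_{q\in B_F}v_{p-q},\qquad E_p=e_p+\Sigma^x_p.$$

Let $\rho_k=\sum_pc_{p+k}^*c_p$, and let $\phi(x)=\Omega^{-1}\sum_kv_ke^{-ik\cdot x}\rho_k$ be the electrostatic potential. Then $[\psi(x),V]=\phi(x)\psi(x)$, so that

$$[c_p,\mathcal H]=E_pc_p+F_p,\qquad F_p=\Omega^{-1/2}\int e^{-ip\cdot x}:\!\phi(x)\psi(x)\!:dx .$$

Expanding $(z-\omega)^{-1}$ around $\omega=E_p$ gives the exact formula

$$G(p,z)=\frac1{z-E_p}+\frac{\Delta_p+M_p(z)}{(z-E_p)^2},\tag{2.1}$$

where

$$\Delta_p=\int(\omega-E_p)\,dA_p=-\frac1\Omega\sum_qv_{p-q}\big(n_q-1_{B_F}(q)\big),$$

$$M_p(z)=\int\frac{(\omega-E_p)^2}{z-\omega}\,dA_p=\langle F_p(z-\mathcal H)^{-1}F_p^*\rangle+\langle F_p^*(z+\mathcal H)^{-1}F_p\rangle .$$

### 2.2 The Approximation

The formal evaluation of $M_p$ has three steps.

**Step 1.** Only momentum transfers and frequencies of order $h$ are kept.

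**Step 2.** The potential follows the linearized Hartree equation [1, 18]. Let $D=1/(2\pi^2)$, and let $\operatorname{av}$ be the average over $u\in S^2$. In units of $h$, the dielectric function is

$$\varepsilon(k,z)=1+\frac D{|k|^2}\operatorname{av}\frac{k\cdot u}{k\cdot u-z}.$$

It defines positive measures $\sigma_k$ on $(0,\infty)$, and a measure $\sigma$, by

$$\frac1{|k|^2}\Big(1-\frac1{\varepsilon(k,z)}\Big)=\int\frac{2\omega}{\omega^2-z^2}\,d\sigma_k(\omega),\qquad d\sigma=\frac{dk}{(2\pi)^3}\,d\sigma_k(\omega).$$

The measure $\sigma$ is the predicted spectrum of the fluctuations of $\phi$. Letting $z\to0$ shows that $\int\omega^{-1}d\sigma<\infty$.

**Step 3.** The factors $\phi$ and $\psi$ in $F_p$ evolve independently, the second one freely.

For $e_p=hs$ and $z=h\zeta$, these steps give $M_p(z)\approx h^3\Sigma^{GW}(s,\zeta)$, with

$$\Sigma^{GW}(s,\zeta)=\int\Big[\frac{1(k_3<s)}{\zeta-s+k_3-\omega}+\frac{1(k_3>s)}{\zeta-s+k_3+\omega}\Big]d\sigma=\int\frac{dm_s(y)}{\zeta-s-y}.\tag{2.2}$$

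Here $m_s$ is the image of $\sigma$ under $(k,\omega)\mapsto\operatorname{sgn}(s-k_3)\,\omega-k_3$. This is the correlation part of Hedin's self-energy at high density.

## 3 Main Results

Fix $s_0>0$ and let $\mathcal S=\{p:|e_p|\le s_0h\}$. We write $\operatorname{Av}_p$ for the average over $p\in\mathcal S$.

**Theorem 1.** *Let $g_0,C_0,s_0>0$ be fixed, and let $\Psi$ be any ground state. For every compact subset $\mathcal K$ of the open upper half-plane,*

$$\lim_{k_F\to\infty}\operatorname{Av}_p\,\sup_{\zeta\in\mathcal K}\Big|\frac{\Sigma(p,h\zeta)-\Sigma_p^x}{h^3}-\Sigma^{GW}\Big(\frac{e_p}h,\zeta\Big)\Big|=0.$$

*Furthermore, if $f$ is bounded and continuous on $\mathbb R$ and $C^2$ near $0$, then*

$$\int f\Big(\frac{\omega-E_p}h\Big)dA_p(\omega)=f(0)+h^2\int\frac{f(y)-f(0)-yf'(0)}{y^2}\,dm_{e_p/h}(y)+h^2r_p,\tag{3.1}$$

*where $\operatorname{Av}_p|r_p|\to0$.*

Some remarks follow. Remarks 2 and 3 recall known evaluations of the explicit measure $m_s$, and are not used in the proof.

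**1.** In the original units, the plasma frequency is of order $k_F^{3/2}$ and the exchange term is of order $k_F$. The theorem identifies the next term of the self-energy, of order $k_F^{1/2}$, with its full frequency dependence. Away from its main peak, the spectral function is $h^2y^{-2}dm_s(y)$ to leading order.

**2.** For small $|k|$, the measure $\sigma_k$ has an atom at the plasmon frequency, given by

$$\omega(k)^2=\omega_P^2+\tfrac35|k|^2+O(|k|^4),\qquad\omega_P^2=D/3.$$

This is the dispersion relation found in [17] for the effective Hamiltonian. The atom has mass about $\omega_P/(2|k|^2)$. For $s\ne0$ it gives $m_s$ a logarithmic peak at $y=\operatorname{sgn}(s)\,\omega_P$. This is the plasmon satellite [6], which by (3.1) is present in the spectrum of $H_{N\pm1}$.

**3.** Taking $f(y)=e^{-iy\tau}$, the survival probability of an electron at time $\tau/h$ is

$$1-2h^2\int y^{-2}(1-\cos y\tau)\,dm_s(y)+o(h^2).$$

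For large $\tau$ this describes decay at the rate $2\pi h^3m_s'(0)$, where $m_s'$ is the density. As $s\to0$ the rate is asymptotic to $h^3s^2/(32\sqrt D)$, the Quinn–Ferrell law [4] for one spin state.

**4.** The theorem holds in the mean over $p$, and it resolves energies on the scale of the plasma frequency. It does not resolve the much narrower line shape of the main peak. The torus contains about $k_F^{3/2}$ screening volumes, so (2.2) is the infinite-volume formula. We do not, however, treat the thermodynamic limit at fixed density.

**Outline of the proof.** Instead of diagonalizing $H$, we analyze equations of motion. The main difficulty is that the correlation energy exceeds the plasma frequency by a factor of order at least $k_F^{3/2}$. The ground state therefore has many excitations, and error terms must be estimated locally in space.

Section 4 gives a priori estimates. Section 5 proves the linearized equation for the density, at all wavelengths up to the size of the torus. Section 6 deduces the spectrum of the potential, which is Step 2 above. Section 7 justifies Steps 1 and 3, and Section 8 concludes the proof.

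## 4 A Priori Estimates

Let $R=\exp\sqrt{\log(1/h)}$. It exceeds every power of $\log(1/h)$ and is smaller than every power of $1/h$. We write

- $A\lesssim B$ if $A\le C\log(1/h)^CB$;
- $A\prec B$ if $A\le CR^CB$.

A quantity is *negligible* if it is $O(R^{-n})$ for every $n$. The letter $c$ denotes small positive constants, and $O^\#$ means $O$ or $O^*$. The number of momenta in a set is at most $C\Omega$ times the volume of its $h^2$-neighbourhood. All vectors have $N+O(1)$ particles.

Since $\Delta_p$ and $M_p$ are expectations of translation invariant operators, we may assume by convexity that $\Psi$ has definite total momentum.

Let $\tilde c_p=c_p^*$ for $p\in B_F$ and $\tilde c_p=c_p$ otherwise, and put

$$H_0=\sum_p|e_p|\tilde c_p^*\tilde c_p,\qquad\mathcal N=\sum_p\tilde c_p^*\tilde c_p,\qquad K=H_0+h^2\mathcal N.$$

An *annihilator* is an operator $\tilde\psi(x)=\Omega^{-1/2}\sum_p\theta(p)e^{\pm ip\cdot x}\tilde c_p$. Here $|\theta|\le1$, and $\theta$ is supported outside $B_F$ (sign $+$) or inside $B_F$ (sign $-$). Its adjoint is a *creator*, and both are called *legs*. A leg has *depth* $w$ if $w/2\le|e_p|+h^2\le2w$ on the support of $\theta$.

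The field $\psi$ is a sum of legs of dyadic depths. We take all cutoffs smooth, except the one at the Fermi surface. We write $\psi=\psi_<+\psi_>$, where $\psi_>$ carries the momenta $|p|>2$.

Two bounds are used throughout.

- The *Pauli bound* $\|\tilde\psi(x)\|^2=\Omega^{-1}\sum_p|\theta(p)|^2$. This is $O(w)$ at depth $w\le C$, and $O(\lambda^3)$ for momenta $|p|\le\lambda$.
- The *energy bound* $\int\|\tilde\psi(x)\xi\|^2dx\le w^{-1}\langle\xi,K\xi\rangle$, valid if $|e_p|+h^2\ge w$ on the support of $\theta$.

We use the norms

$$\|\xi\|_\pm=\|(1+h^2|\mathcal H|)^{\pm1/2}\xi\|,\qquad\|O\xi\|_2^2=\frac1\Omega\int\|O(x)\xi\|^2dx,\qquad\|O\xi\|_\infty=\sup_x\|O(x)\xi\|.$$

The last two agree if $\xi$ has definite momentum and $O(x)$ is the translate of $O(0)$. Note that

$$\|\xi\|^2\le\|\xi\|_-\|\xi\|_+,\qquad\|\xi\|_+\le2\|\xi\|+h^2\|\mathcal H\xi\|.\tag{4.1}$$

### 4.1 The Energy Inequality

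As in [3, 11], let $L_k=(B_F+k)\setminus B_F$ and $B_k^*=\sum_{p\in L_k}c_p^*c_{p-k}$. We write $\rho_k=B_k^*+\rho_k'$. The following is a correlation inequality in the spirit of [7, 8, 12].

**Proposition 1.** *It holds that*

$$\langle\xi,K\xi\rangle+\frac1\Omega\sum_{|k|\le h}v_k\|\rho_k\xi\|^2+\frac1\Omega\sum_{|k|>h}\frac{v_k}{1+|k|^2}\|\rho_k'\xi\|^2\lesssim h^{-2}\|\xi\|_+^2.$$

**Proof:** Let $\|\xi\|=1$. In this proof $K$ and $\mathcal N$ also denote expectations in $\xi$.

By Plancherel, $\sum_k\|B_k\xi\|^2$ is $\Omega$ times the squared $L^2(dx)$ norm of a product of two annihilators applied to $\xi$. Decompose both into depths, and apply the energy bound to the deeper one and the Pauli bound to the other. This gives

$$\sum_k\|B_k\xi\|^2\lesssim\Omega K.\tag{4.2}$$

Filling the $N$ lowest plane waves changes $O(h^{-4})$ occupation numbers of the Fermi state, each at a cost $O(h^2)$. Hence $\mathcal H\ge H_0+V-\langle V\rangle_0-Ch^{-2}$.

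Split $v=v^l+v^s$ with $v^s_k=h^2/(1+|k|^2)$. We give $v^s$ the zero mode $h^2$, which changes $V-\langle V\rangle_0$ by $O(h^{-2})$. Then $v^s(x)\ge0$ and $\Omega^{-1}\sum_kv_k^l\le Ch^2$.

*Long range.* We have

$$V^l-\langle V^l\rangle_0=\frac1{2\Omega}\sum_kv_k^l\big(\rho_k^*\rho_k-|L_k|\big)+O(h^{-2}),\qquad|L_k|\le C\Omega\min(|k|,1).$$

For $|k|\le h$ we keep $\rho_k^*\rho_k$, and the terms $|L_k|$ cost $Ch^{-2}$. For $|k|>h$, the anticommutation relations give

$$[B_k,\rho_k']=0,\qquad|L_k|-\mathcal N\le[B_k,B_k^*]=[\rho_k',\rho_k'^*]\le|L_k|.$$

So the cross term in $\|\rho_k\xi\|^2$ is $2\operatorname{Re}\langle\rho_k'^*\xi,B_k\xi\rangle$, and

$$\|\rho_k\xi\|^2-|L_k|\ge(\|\rho_k'\xi\|-\|B_k\xi\|)^2-\mathcal N-2|L_k|^{1/2}\|B_k\xi\|.$$

Since $\sum_kv_k^2|L_k|\lesssim h^4\Omega^2$, the negative terms cost $Ch^2\mathcal N$ plus a term $\lesssim h^{-1}K^{1/2}$, by (4.2).

*Short range.* Let $\Pi=\psi(y)\psi(x)$ and $\Pi_<=\psi_<(y)\psi_<(x)$. Since $v^s\ge0$, we may use

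$$\Pi^*\Pi\ge\Pi_<^*\Pi_<+2\operatorname{Re}(\Pi-\Pi_<)^*\Pi_<.$$

The operator $\int v^s(x-y)\psi^*(y)\psi_<(y)\,dy$ has norm at most $Ch^2$. Indeed, its part at frequency $\lambda\ge1$ has norm at most $Ch^2\lambda^{-2}\lambda^{3/2}$. Each cross term contains a factor $\psi_>^*$, and so costs at most $Ch^{-1}K^{1/2}$.

Now normal order $\Pi_<^*\Pi_<$. The constant is $\langle V^s\rangle_0$. Terms with both a creator and an annihilator cost $Ch^2\mathcal N$. Terms with four legs of one kind cost $\lesssim h^{-1}K^{1/2}$, by the energy bound on the deepest leg.

Finally, counting momenta with $|e_p|\le4Ah^2$ gives $Ah^2\mathcal N\le\frac14H_0+C_Ah^{-2}$ for every $A$. All error terms can thus be absorbed into $H_0$. This bounds $K$, the first sum, and the second sum with $\|\rho_k'\xi\|-\|B_k\xi\|$ in place of $\|\rho_k'\xi\|$. One more use of (4.2) completes the proof. $\square$

Let $\chi_\lambda(k)$ be a smooth even dyadic partition of unity. It defines $v_\lambda$, $\phi_\lambda$, $\phi_{\le\lambda}$ and $\phi_{>\lambda}$, and $\|v_\lambda\|_{L^1}\le Ch^2\lambda^{-2}$. We split $\phi_\lambda=B_\lambda^*+\phi_\lambda'$ according to $\rho_k=B_k^*+\rho'_k$. Then

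$$[B_\lambda,B_\lambda^*]\le\Omega^{-2}\sum_k\chi_\lambda^2v_k^2|L_k|\le Ch^4\min(1,\lambda^{-1}).$$

For $\|\xi\|_+\le1$ and $\lambda\ge2h$, Proposition 1 and (4.2) give

$$\|B_\lambda\xi\|_2\lesssim h^4\lambda^{-2},\qquad\|\phi_\lambda'\xi\|_2\lesssim h^3(1+\lambda^{-1}),\tag{4.3}$$

$$\|\phi_{>\lambda}\xi\|_2\lesssim h^2\min(1,\lambda^{-1/2})+h^3,\qquad\|\nabla\phi_{\le\lambda}\xi\|_2\lesssim\lambda h^2\ \ (\lambda\le1),\qquad\|\phi\xi\|_2\lesssim h.\tag{4.4}$$

Here frequencies above $h^{-8}$ are bounded by $\|\rho_k\|\le CN$, and the last estimate uses $|k|\ge2\pi/L$.

### 4.2 Local Estimates

Let $\lambda_0$ be a dyadic number of order $h^{9/10}$. For $r\in\{2,\infty\}$, let $\|\xi\|_{(r)}$ be the supremum of the following quantities:

- $\|\xi\|$;
- $h^{-2}w^{1/2}\|\tilde\psi\xi\|_r$, over all $w$ and all annihilators supported in $\{|e_p|+h^2\ge w\}$;
- for $r=2$ only, $h^{-2}\lambda_0^{-1}\|\nabla\phi_{\le\lambda_0}\xi\|_2$.

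We have shown that $\|\xi\|_{(2)}\lesssim\|\xi\|_+$ and $\|\Psi\|_{(\infty)}\lesssim1$. In particular $\langle\mathcal N\rangle\lesssim h^{-4}$, and $\|\tilde\psi\Psi\|\lesssim h$ for every annihilator.

Suppose that $g$ has frequencies $|k|\le C\kappa$, where $\kappa\ge1/L$. Then $\|g\|_{L^2}\le C\kappa^{3/2}\|g\|_{L^1}$. With $\vartheta=(\kappa L)^{3/2}$, the Cauchy–Schwarz inequality gives, for legs of depths at least $w_1$ and $w_2$,

$$\Big|\Big\langle\xi,\int g\,\tilde\psi_1^*O\tilde\psi_2\,dx\;\eta\Big\rangle\Big|\le\frac{C\vartheta h^4}{\sqrt{w_1w_2}}\,\|g\|_{L^1}\sup_x\|O(x)\|\;\|\xi\|_{(2)}\|\eta\|_{(\infty)}.\tag{4.5}$$

**Lemma 1.** *Let $\psi_1,\psi_2$ be obtained from $\psi$ by bounded Fourier multipliers supported in $|p|\le C$. Let $g$ have frequencies $|k|\le\lambda$, with $ch^2\le\lambda\le C$. Then $U=\int g:\!\psi_1^*\psi_2\!:dx$ and its translates obey*

$$\|U\eta\|_r\lesssim(h^2+\lambda^2)\|g\|_{L^1}\|\eta\|_{(r)}.$$

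*The term $\lambda^2$ is absent if both legs are annihilators.*

**Proof:** Decompose into depths. Call a term *good* if one leg is an annihilator whose depth is at least $1/16$ of the depth of the other leg. For a good term, the definition of $\|\cdot\|_{(r)}$ and the Pauli bound give $Ch^2\|g\|_{L^1}\|\eta\|_{(r)}$.

In any other term, the two legs lie on opposite sides of the Fermi surface or have well separated depths. Their momenta differ by at most $\lambda$, so both depths are $O(\lambda)$. Such a term has the form $d\Gamma(A)$, with

$$\|A\|_{HS}^2\le C\lambda\|g\|_{L^2}^2\le C\lambda^4\|g\|_{L^1}^2.$$

Its adjoint is good, and $\|d\Gamma(A)\eta\|^2\le\|d\Gamma(A)^*\eta\|^2+2\|A\|_{HS}^2\|\eta\|^2$. $\square$

For a real even potential $W$, let $V^W$ and $\phi^W$ be the corresponding interaction and field. Let $\|W\|_*$ be the infimum, over all splittings $W=W'+W''$, of

$$\Omega^{-1}\sum_k|W_k'|+\Big(\Omega^{-1}\sum_k|W_k''|^2\Big)^{1/2}.$$

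Thus $\|v\|_*\le Ch^2$, $\|v_{\le\lambda}\|_*\le Ch^2\lambda$ and $\|v_{>\lambda}\|_*\le Ch^2\lambda^{-1/2}$.

**Lemma 2.** *With $\varrho=\|\xi\|+\|\psi\xi\|_\infty$, it holds that*

$$\|[c(f),V^W]^\#\xi\|\le C\|f\|\big(\|\phi^W\xi\|_\infty+\|W\|_*\varrho\big).$$

*In particular, let $\xi$ be normalized with definite momentum, and let $f_1,\dots,f_n$ have momenta $|p|\le\Lambda$, where $\Lambda\ge1$. Then*

$$\|[c(f),V]^\#c^\#(f_1)\cdots c^\#(f_n)\xi\|\le C_n\Lambda^{3/2}\big(\|\phi\xi\|_\infty+h^2\big)\|f\|\prod_j\|f_j\|.\tag{4.6}$$

**Proof:** Write $F(f)=[c(f),V^W]=\int\bar f\phi^W\psi$ and $f_k=e^{ik\cdot x}f$. From $[\psi(x),\phi^W(y)]=W(x-y)\psi(x)$ we obtain

$$\{F(f),F(f)^*\}=\int|f|^2(\phi^W)^2-\frac2\Omega\operatorname{Re}\sum_kW_k\,c^*(f_k)F(f_k)-\frac1{\Omega^2}\sum_{k,l}W_kW_l\,c^*(f_{k+l})c(f_{k+l}).$$

For normalized $f$, the numbers $u_k=\|c(f_k)\xi\|$ obey $u_k\le\varrho$ and $\Omega^{-1}\sum_ku_k^2\le\varrho^2$. Let $S$ be the supremum of $\|F(f)\xi\|$ over normalized $f$. It is finite for $\xi$ in the form domain, by Hardy's inequality. Young's inequality gives

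$$\|F(f)\xi\|^2+\|F(f)^*\xi\|^2\le\|\phi^W\xi\|_\infty^2+2S\|W\|_*\varrho+\|W\|_*^2\varrho^2.$$

Taking the supremum over $f$ proves the first claim. For (4.6), commute $\phi(x)$ and $\psi(x)$ through the factors $c^\#(f_j)$. Here we use $\|f_j\|_{L^\infty}\le C\Lambda^{3/2}\|f_j\|$ and $\|v(\cdot-x)f_j\|\le Ch^2\Lambda^{3/2}\|f_j\|$. $\square$

**Lemma 3.** *Let $\lambda\ge2h$, and let $\tilde\psi$ be an annihilator with bounded momenta. Then $:\!\phi_\lambda\tilde\psi\!:$ and $:\!\phi_\lambda\tilde\psi^*\!:-B_\lambda^*\tilde\psi^*$, applied to $\Psi$, have norms*

$$\lesssim(1+\lambda)h^3\big(\lambda^{-1}\|\tilde\psi\|+1\big).$$

**Proof:** The second operator is $\tilde\psi^*\phi_\lambda'$, and (4.3) applies. The first is

$$\tilde\psi\phi_\lambda'+[\phi_\lambda',\tilde\psi]+B_\lambda^*\tilde\psi.$$

The commutator is $Ch^2\lambda$ times an annihilator. Finally,

$$\|B_\lambda^*\tilde\psi\Psi\|\le\|\tilde\psi\|\,\|B_\lambda\Psi\|+Ch^2\|\tilde\psi\Psi\|.\qquad\square$$

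## 5 The Equation of Motion for the Density

Let $1/L\le\kappa\le hR$. A *symbol of size $\mathfrak a$ at scale $\kappa$* is a smooth function $a(k,p)$, supported in $|k|\le C\kappa$ and $|p|\le5$, such that $|\partial_k^j\partial_p^la|\prec\mathfrak a\kappa^{-|j|}$ for all multi-indices $j,l$. We put

$$X(a)=\frac1\Omega\sum_{k,p}a(k,p+k/2)\,c_{p+k}^*c_p.$$

Its translate $X(a)(x)$ has an additional factor $e^{-ik\cdot x}$. Fourier transforming in $p$ gives

$$X(a)=\int_{\mathbb R^3}dz\int dx\,g_z(x)\psi^*(x+z)\psi(x),\qquad\int(1+|z|)\|g_z\|_{L^1}dz\prec\mathfrak a,\tag{5.1}$$

where $g_z$ has frequencies $O(\kappa)$. Momentum cutoffs may be inserted on both fields, so Lemma 1 applies to $X(a)$. Without the factor $|z|$, the bound in (5.1) needs only two $p$-derivatives in $L^2$.

For $a$ vanishing at $k=0$, we define $\mathcal R(a)$ by

$$[\mathcal H,X(a)]=X(k\cdot p\;a)+\frac D\Omega\sum_k\operatorname{av}\big[k\cdot u\;a(k,u)\big]v_k\rho_k+\mathcal R(a).\tag{5.2}$$

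In this section we prove the following.

**Proposition 2.** *There is $c_0>0$ such that, for symbols of size one,*

$$\|\mathcal R(a)\Psi\|_-\le C\kappa h^{2+c_0}.$$

*If $\kappa\ge h/R$, then also*

$$|\langle\xi,\mathcal R(a)\eta\rangle|\le C\kappa h^{2+c_0}\|\xi\|_{(2)}\|\eta\|_{(\infty)}.$$

**Proof:** The kinetic energy gives exactly $X(k\cdot p\;a)$, while

$$[V,X(a)]=\int dz\int dx\,g_z(x)\,\psi^*(x+z)\big(\phi(x+z)-\phi(x)\big)\psi(x).\tag{5.3}$$

The part of $\phi$ with frequency $q$ comes with a difference of two values of $a$, whose momentum arguments differ by $q$. So for $|q|\le C$ we may restrict both outer fields to bounded momenta. For large $|q|$ we treat the two terms separately. In each, one outer field has bounded momentum and the other has momentum of order $|q|$.

In Steps 1–3 we estimate matrix elements between vectors with $\|\xi\|_{(2)}=\|\eta\|_{(\infty)}=1$. We will use that $\vartheta\prec\kappa h^{-5/2}$.

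*Step 1: frequencies below $\lambda_0$.* Commute $\phi_{\le\lambda_0}$ to the left in (5.3). This produces a one-body term with the factor $v_{\le\lambda_0}(z)-v_{\le\lambda_0}(0)=O(|z|h^2\lambda_0^2)$. By Lemma 1 it contributes $\prec h^4\lambda_0^2$.

In the remaining term, write $\psi^*\psi=\langle\psi^*\psi\rangle_0+:\!\psi^*\psi\!:$. The first part gives $\Omega^{-1}\sum_kv_k\rho_k$ with the coefficients

$$\frac1\Omega\sum_{p\in B_F}\big(a(k,p+k/2)-a(k,p-k/2)\big)=D\operatorname{av}[k\cdot u\;a]+O(R^C|k|h^2).\tag{5.4}$$

Here we used Taylor's formula, a Riemann sum with spacing $O(h^2)$, and the divergence theorem. The main term is the one in (5.2). The error contributes $\prec\vartheta h^2\|\nabla\phi_{\le\lambda_0}\xi\|_2$.

In the second part, only frequencies $O(\lambda_0)$ of $:\!\psi^*\psi\!:$ contribute, so it may be smoothed at that scale. By Lemma 1 and Cauchy–Schwarz, it contributes $\prec\vartheta\cdot\lambda_0h^2\cdot\lambda_0^2$.

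Altogether the errors of this step are $\prec\vartheta h^2\lambda_0^3\prec\kappa h^{2+1/5}$.

*Step 2: exchange terms.* We normal order the part of (5.3) containing $\phi_{>\lambda_0}$. There is no constant, since $k\ne0$, and no direct term, since $\kappa\ll\lambda_0$. The quadratic term is $X(b)$, where

$$b(k,p)=\frac1\Omega\sum_{p'\in B_F}\big(J(p'+k/2)-J(p'-k/2)\big),\qquad J(p')=(v_{>\lambda_0})_{p-p'}\big(a(k,p)-a(k,p')\big).$$

For $|l|\le2$ we have

$$|\partial_k^j\partial_p^lb|\prec\kappa^{1-|j|}h^2\lambda_0^{-2}(1+|p|)^{-2}.$$

Apply (5.1), then Lemma 1 to bounded momenta and (4.5) to $\psi_>^*\psi_>$. The contribution is $\prec\kappa h^4\lambda_0^{-2}\asymp\kappa h^{2+1/5}$.

*Step 3: quartic terms.* Fix a dyadic $\lambda>\lambda_0$. We have

$$\|v_\lambda(\cdot+z)-v_\lambda\|_{L^1}\le Ch^2\lambda^{-2}\min(1,\lambda|z|).$$

So the normal ordered part is a superposition, of total weight $\prec c_\lambda:=h^2\lambda^{-2}\min(1,\lambda)$, of operators

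$$\int g(x):\!\psi^*(x+z)\psi(x)\;\psi^*(x+y)\psi(x+y)\!:dx,\qquad\|g\|_{L^1}=1.$$

Each of the two bilinears transfers a momentum of order $\lambda$. We decompose into legs and discard the combinations that cannot do so. There are three cases.

(a) *Both fields at $x+y$ are $\psi_>$.* Then (4.5) gives $C\vartheta h^4(1+\lambda)^{3/2}$.

In the other two cases all depths are bounded if $\lambda\le C$. For large $\lambda$, two legs have bounded momenta and two have momenta of order $\lambda$.

(b) *Both creators and annihilators occur.* For $\lambda\le C$, apply (4.5) to the deepest creator and the deepest annihilator. If there are two of each, this gives $C\vartheta h^4$. If there are three of one kind, two of these belong to the same bilinear. They lie on opposite sides of the Fermi surface, and so have depth $O(\lambda)$. This gives $C\vartheta h^3\lambda^{1/2}$.

For large $\lambda$, apply (4.5) to a leg of momentum $\lambda$ and any leg of the opposite kind. This gives $C\vartheta h^3\lambda^{1/2}$ again.

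Summing over $\lambda$, cases (a) and (b) contribute $\prec\vartheta h^5\lambda_0^{-1/2}\prec\kappa h^{2+1/20}$.

(c) *All four legs are of one kind.* Let $\tilde\psi$ be the deepest leg and $w$ its depth. Let $O'$ be the product of the other three, and $\mathfrak p$ the product of their Pauli bounds. Four annihilators give $C\mathfrak ph^2w^{-1/2}$ directly.

For four creators, anticommuting $\tilde\psi$ with $\tilde\psi^*$ and using Plancherel gives

$$\Big\|\int g\,\tilde\psi^*O'\eta\,dx\Big\|^2\le\|g\|_{L^2}^2\,\mathfrak p^2+\iint|g(x)||g(x')|\,\|\tilde\psi(x')O'(x)\eta\|^2\,dx\,dx'.$$

Now move $\tilde\psi(x')$ through $O'(x)$. Each contraction is a function of $x-x'$ whose $L^2$ norm is at most the Pauli bound of the contracted leg. By Young's inequality, the right side is at most $C\mathfrak p^2(\kappa^3+h^4/w)$.

For $\lambda\le C$ we have $w\le C\lambda$ and $\mathfrak p\le Cw^{3/2}$. For large $\lambda$ we have $w\asymp\lambda^2$ and $\mathfrak p\le C\lambda^{3/2}$. So each term in case (c) is bounded by a constant times

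$$\lambda^{3/2}\kappa^{3/2}+\begin{cases}wh^2,&\lambda\le C,\\ \lambda^{1/2}h^2,&\lambda\ge C.\end{cases}\tag{5.5}$$

Multiplying by $c_\lambda$ and summing, we get $\prec h^2\kappa^{3/2}+h^4$.

This proves both claims when $\kappa\ge h^{2-\gamma}$, for any fixed $\gamma>0$.

*Step 4: the longest wavelengths.* Fix $0<\gamma\ll\gamma_1\ll\gamma_2\ll1$. Let $\kappa\le h^{2-\gamma}$ and $\eta=\Psi$. Since $\kappa\ge1/L$, it remains to improve the term $h^4$ in case (c) to $h^{4+c}$.

If $\lambda\ge h^{-\gamma_1}$, or if $\lambda\ge h^{\gamma_1}$ and $w\le h^{2\gamma_1}$, this follows from (5.5).

If $\lambda\le h^{\gamma_1}$, we do not decompose into depths. Instead we move one bilinear onto $\xi$ and apply Lemma 1 to both. One of the two then consists of annihilators, and the result is

$$\prec\vartheta c_\lambda\lambda^2h^2\le Ch^{4+\gamma_1-3\gamma/2}.$$

We are left with $O=\int g\,\tilde\psi_1\tilde\psi_2\tilde\psi_3\tilde\psi_4\,dx$ and its adjoint. Here $\int g=0$, all momenta are $O(h^{-\gamma_1})$, and $\tilde\psi_4$ has depth $w\ge h^{2\gamma_1}$. Let $\varpi$ denote any factor $Ch^{-C\gamma_1}$. Since $c_\lambda\le\varpi h^2$, it suffices to show that

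$$\|O^\#\Psi\|\le\varpi h^{2+\gamma_2/4}.\tag{5.6}$$

Normal ordering $OO^*$ gives

$$\|O^*\Psi\|^2\le\|O\Psi\|^2+\varpi(\kappa^{3/2}h^2+\kappa^3).$$

Indeed, a partly contracted term keeps a creator and an annihilator, each worth a factor $h$, and one contraction integrates against $|g(x)g(x')|$ to at most $\varpi\kappa^{3/2}$. In the fully contracted term, two contractions integrate to at most $\varpi\kappa^3$.

Moreover $\|O\Psi\|_+\le\varpi h^2$, by (4.1), (4.4) and (4.6). So (5.6) follows once we show $\|O\Psi\|_-\le\varpi h^{2+\gamma_2/2}$.

Let $O_\beta$ be $O$ with every multiplier multiplied by $e^{-\beta|e_p|}$. Since $\partial_\beta O_\beta=[H_0,O_\beta]$, we have

$$O\Psi=\int_0^\infty e^{-\beta\mathcal H}[V,O_\beta]\Psi\,d\beta.$$

We have $\mathcal H\ge0$ on $N$ particles, and the last leg decays like $e^{-cw\beta}$. So the integral costs only a factor $\varpi$.

Test $[V,O_\beta]\Psi$ against $\xi$ with $\|\xi\|_+=1$. At most $\varpi$ total momenta occur, so we may take $\xi$ of definite momentum. Then $\|\phi\xi\|_\infty\lesssim h$ by (4.4).

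If $V$ acts on one of the first three legs, move that commutator and the legs to its left onto $\xi$. By (4.6) and $\|\tilde\psi_4\Psi\|\le\varpi h^2$, the result is at most $\varpi h^3$.

The commutator of $V$ with $\tilde\psi_4$ is $(\phi\psi)^\#$ integrated against a kernel. This kernel has $L^1$ norm at most $\varpi$, because the multiplier of $\tilde\psi_4$ is smooth. Let $\lambda_1=h^{\gamma_2}$, and split $\phi$ into three parts.

- For $\phi_{\le\lambda_1}$, the field $\psi^\#$ is still an annihilator of depth of order $w$. Moving $\phi_{\le\lambda_1}$ onto $\xi$ gives $\varpi h^3$.
- For $\phi_{>1/\lambda_1}$, Lemma 2 and (4.4) give $\varpi h^{2+\gamma_2/2}$.
- For the frequencies in between, Lemma 3 leaves only the terms with three creators, up to an error $h^{3-C\gamma_2}$. (The exchange contraction is smaller still.) These terms have total weight $h^{2-C\gamma_2}$. Normal order their product with $\tilde\psi_1\tilde\psi_2\tilde\psi_3$. The constant does not depend on $x$, and drops out because $\int g=0$. Every other term ends in an annihilator, and gives $h^{3-C\gamma_2}$.

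This proves (5.6). $\square$

## 6 The Screened Potential

Let $\mu_k$ be the spectral measure of $\mathcal H$ in the vector $\rho_k\Psi$. The measure

$$\nu=\Omega^{-2}\sum_kv_k^2\,\delta_k\otimes\mu_k$$

on pairs $(k,\omega)$, $\omega\ge0$, is the exact spectrum of the potential. The $f$-sum rule $\langle[\rho_k^*,[\mathcal H,\rho_k]]\rangle=N|k|^2$ gives

$$\int\chi_\kappa\,\omega\,d\nu\le Ch^4\kappa.\tag{6.1}$$

**Proposition 3.**

1. *It holds that $\|\phi\Psi\|\lesssim h^2$ and $\|\phi_{\le h/R}\Psi\|\lesssim R^{-1/2}h^2$.*
2. *For $h/R\le\kappa\le hR$ and every $n\geq 1$,*
$$\int_{\omega\le hR^{-n}}\chi_\kappa\,d\nu\lesssim R^{5-n}h^4,\qquad\int\frac{\chi_\kappa\,d\nu}{h+\omega}\le Ch^3\min\Big(\frac\kappa h,\frac h\kappa\Big).$$
3. *In the variables $(k/h,\omega/h)$, the measure $h^{-4}\nu$ converges weakly to $\sigma$ on every annulus $0<r_1\le|k|/h\le r_2$.*

Fix a smooth function $\chi(p)$ equal to $1$ for $|p|\le3$ and to $0$ for $|p|\ge4$. To exclude static fluctuations we need the following many-body form of velocity averaging [19].

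**Lemma 4.** *Let $R^{-n}\le\epsilon\le1$, and let $m$ be bounded and supported in $|k|\asymp\kappa\le hR$. Then the symbol*

$$b=m(k)\chi(p)\frac{\epsilon\kappa}{k\cdot p-i\epsilon\kappa}$$

*obeys $\|X(b)\Psi\|\lesssim\epsilon^{1/2}(h^2+\kappa^2)$.*

**Proof:** Decompose as in Lemma 1. The terms that are not good have

$$\|A\|_{HS}^2\le\Omega^{-2}\sum_k\sum_{|e_p|\le C\kappa}|b|^2\le C\epsilon\kappa^4.$$

So it suffices to treat an annihilator of depth $w$ together with a leg of depth $w'\le16w$.

Divide the momenta of the annihilator into cubes $\square$ of side $\epsilon$, with centres $p_\square$. Expand $b$ in a Fourier series on each enlarged cube. The coefficient with index $j\in\mathbb Z^3$ is bounded by

$$C(1+|j|)^{-4}\beta_\square(k),\qquad\beta_\square(k)=\frac{\epsilon}{\epsilon+|k\cdot p_\square|/\kappa}.$$

Since $\kappa\ll\epsilon$, the other leg lies in the enlarged cube. Let $\pi_\square$ be its squared Pauli bound. Then $\sum_\square\beta_\square(k)^2\pi_\square\le C\epsilon w'$ for every $k$.

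Different $k$ give orthogonal vectors. For each $j$, apply Cauchy–Schwarz in $\square$ with the weights $\pi_\square$, and then Plancherel in $k$. This bounds the squared norm by

$$C(1+|j|)^{-8}\epsilon w'\sum_\square\|\tilde\psi_\square\Psi\|^2\lesssim(1+|j|)^{-8}\epsilon w'h^4/w.$$

Summing the norms over $j$ and over the depths proves the claim. $\square$

**Proof of Proposition 3:** Write $\varepsilon_h(k,z)=\varepsilon(k/h,z/h)$. Let $m$ be real, smooth at scale $\kappa$ and supported in $|k|\asymp\kappa$, and let $\phi^m=\Omega^{-1}\sum_km\,v_k\rho_k$.

For $z=i\tau$ with $R^{-n}\le|\tau|/\kappa\le R^n$, the function $\varepsilon_h$ is real, at least $1$, and satisfies $v_k/\varepsilon_h\le C(1+\tau^2/\kappa^2)$. Hence

$$a_z=m(k)\frac{v_k}{\varepsilon_h(k,z)}\frac{\chi(p)}{k\cdot p-z}$$

is a symbol of size $1/\kappa$. By (5.2),

$$[\mathcal H,X(a_z)]-zX(a_z)=\phi^m+X\big(m\,v_k\varepsilon_h^{-1}(\chi-1)\big)+\mathcal R(a_z).$$

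The middle term contains only $\psi_>^*\psi_>$. By (4.5), its matrix elements are $\prec\vartheta h^4\prec h^{5/2}$. So Proposition 2 gives

$$\|X(a_z)\Psi-(\mathcal H-z)^{-1}\phi^m\Psi\|\le Ch^{2+c}/|\tau|.\tag{6.2}$$

Take $\tau=\kappa R^{-n}$. Then Lemma 4 applies to $\tau a_z$, and

$$\|1(\mathcal H\le\tau)\phi^m\Psi\|\le2\tau\|(\mathcal H-i\tau)^{-1}\phi^m\Psi\|\lesssim R^{-n/2}(h^2+\kappa^2).\tag{6.3}$$

This gives the first bound in part 2.

Next we compute $\langle[\phi^{m'},X(a_z)]\rangle$ in two ways, where $m'$ is the indicator of an annulus containing the support of $m$.

First, $X(a_z)^*$ is $-X(a_z)$ with $m(k)$ replaced by $m(-k)$. So (6.2) applies to both terms of the commutator.

Second, the anticommutation relations give

$$\langle[\phi^{m'},X(a_z)]\rangle=\Omega^{-2}\sum_{k,p}v_kn_p\big(a_z(k,p+k/2)-a_z(k,p-k/2)\big).$$

We evaluate this by (5.4) and $\sum_p|n_p-1_{B_F}(p)|=\langle\mathcal N\rangle\lesssim h^2\Omega$. With $N_*^2=\nu(|k|\le ChR)$, the two computations give

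$$\int\Big(\frac{m(k)}{\omega-z}+\frac{m(-k)}{\omega+z}\Big)d\nu=\frac1\Omega\sum_km\,v_k\Big(1-\frac1{\varepsilon_h}\Big)+O\Big(\frac{h^{2+c}(h^2+N_*)}\kappa\Big).\tag{6.4}$$

Take $m=\chi_\kappa$ and $\tau=\kappa R^{-n}$. Since $0\le1-1/\varepsilon_h\le\min(1,Dv_k)$,

$$\int_{\omega\ge\tau}\frac{\chi_\kappa\,d\nu}\omega\le Ch^2\kappa\min\Big(1,\frac{h^2}{\kappa^2}\Big)+C\frac{h^{2+c}(h^2+N_*)}\kappa.\tag{6.5}$$

Put $\Lambda=\min(\max(\kappa,h),\kappa R^n)$. We use (6.3) for $\omega\le\tau$, (6.5) for $\tau\le\omega\le\Lambda$, and (6.1) for $\omega\ge\Lambda$. This gives

$$\int\chi_\kappa\,d\nu\le Ch^4\min(1,\kappa/h)+CR^{5-n}h^4+Ch^{2+c/2}N_*.$$

Summing over the $O(\log(1/h))$ scales $\kappa\le ChR$ shows that $N_*\lesssim h^2$. Together with (4.4), this proves part 1. The second bound in part 2 follows from (6.3) and (6.5).

For part 3, the rescaled measures are bounded on each annulus, and they are tight by (6.1). By (6.3) and (6.5), their mass in $\{\omega\le\delta h\}$ is at most $C\delta+o(1)$. So no limit point charges $\omega=0$.

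Now pass to the limit in (6.4) with $z/h$ fixed. The right side is a Riemann sum with spacing $2\pi/(hL)\to0$, so every limit point satisfies the same identity as $\sigma$. A finite signed measure on $\mathbb R$ is determined by its Stieltjes transform on the imaginary axis. Hence every limit point equals $\sigma$. $\square$

## 7 The Equation of Motion for the Electron

By Lemma 2 and Proposition 3, we now have $\|F_p^\#\Psi\|\lesssim h^2$ for every $p$. Let

$$\chi^\circ=\sum_{h/R<\lambda\le hR}\chi_\lambda.$$

Let $\phi^\circ$ and $V^\circ$ correspond to the potential $\chi^\circ v$, and put $F_p^\circ=[c_p,V^\circ]$. Then $\|F_p^{\circ\#}\Psi\|\lesssim h^2$ as well.

### 7.1 Small and Large Momentum Transfers

**Proposition 4.** *It holds that*

$$\operatorname{Av}_p\big\|(|\mathcal H|+h)^{-1}(F_p-F_p^\circ)^\#\Psi\big\|^2\lesssim h^2/R.$$

**Proof:** The frequencies below $h/R$ and above $R$ contribute $\lesssim R^{-1/2}h^2$ to $\|F_p^\#\Psi\|$. This follows from Lemma 2, Proposition 3 and (4.4). The exchange term of $v_{\le hR}$ is $O(h^3R)$.

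It remains to treat $:\!\phi_\lambda\psi\!:$ for $hR<\lambda\le R$. Since $|\mathcal S|\asymp h\Omega$, Plancherel's theorem gives

$$\operatorname{Av}_p\|O_p\Psi\|^2\le Ch^{-1}\|O(0)\Psi\|^2$$

for the Fourier coefficients $O_p$ of a translation covariant family $O(x)$.

Let $\lambda\le1$. For $p\in\mathcal S$ we may restrict $\psi$ to depths $O(\lambda)$. We claim that then

$$\big\|(|\mathcal H|+h)^{-1}:\!\phi_\lambda\psi\!:^\#\Psi\big\|\lesssim h^2\lambda^{-1/2}.\tag{7.1}$$

By Lemma 3, this holds for all terms except $Y=B_\lambda^*\tilde\psi^*$.

Let $Y_\beta$ be $Y$ with its three legs damped by $e^{-\beta|e_p|}$, and put $Z=\int_0^\infty e^{-h\beta}Y_\beta\,d\beta$. Then $[H_0,Z]+hZ=Y$, and so

$$Y\Psi=(\mathcal H+h)Z\Psi-[V,Z]\Psi.$$

Each leg of $Y_\beta$ has squared Pauli bound $O(w_\beta)$, where $w_\beta=\min(\lambda,1/\beta)+h^2$. The damped pair operator obeys (4.3), and its commutator with its adjoint is at most $Ch^4w_\beta/\lambda$. With (4.6), we obtain

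$$\|Y_\beta\Psi\|\lesssim w_\beta^{1/2}\big(h^4\lambda^{-2}+h^2(w_\beta/\lambda)^{1/2}\big),\qquad\|[V,Y_\beta]\Psi\|\lesssim h^4\lambda^{-2}w_\beta^{3/2}.$$

Integrating gives $\|Z\Psi\|\lesssim h^2\lambda^{-1/2}$ and $\|[V,Z]\Psi\|\lesssim h^4\lambda^{-3/2}$. This proves (7.1).

For $1\le\lambda\le R$, the same argument bounds the left side of (7.1) by $CR^Ch^2$. Now sum over $\lambda$. $\square$

### 7.2 Factorization at the Screening Scale

Let $\alpha_t(O)=e^{it\mathcal H}Oe^{-it\mathcal H}$.

**Proposition 5.** *Let*

$$I_p(t)=\int(\chi^\circ)^2\Big[(1-n_{p-k})e^{-it(e_{p-k}+\omega)}+n_{p+k}e^{-it(e_{p+k}-\omega)}\Big]d\nu.$$

*Then $h^{-4}\operatorname{Av}_p\big|\langle\{\alpha_t(F_p^\circ),F_p^{\circ*}\}\rangle-I_p(t)\big|$ is negligible, uniformly for $0\le t\le R/h$.*

The obstacle is that Proposition 3 controls only second moments of the potential, whereas the error terms contain products of two potentials. We therefore truncate one factor.

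In this subsection all symbols are at scale $hR$. For symbols $a,a'$ of size one, we record four facts.

- The one-body operator underlying $X(a)$ has norm $\prec h^3$ and trace norm $\prec1$. This follows from the definition and from (5.1).
- If $a$ vanishes at $k=0$, then $\|X(a)\Psi\|_+\prec h^2$. This follows from Lemma 1, (4.1) and (4.6).
- If $a$ vanishes at $k=0$ and $f$ is normalized with bounded momenta, then $\|X(a)c^\#(f)\Psi\|_+\prec h^2$, in the same way.
- We have $[X(a),X(a')(x)]=X(b_x)$, where $b_x$ has size $h^4(1+h|x|)^{-4}$.

For the last fact, $b_x$ is $\Omega^{-1}$ times a sum over $\prec h^3\Omega$ momenta. Each term is a difference of two products of $a$ and $a'$, whose $p$-arguments differ by $\prec h$. The decay in the distance $|x|$ on the torus follows by summation by parts.

**The linear flow.** Let $a_t$ solve

$$\partial_ta_t=i\big(k\cdot p\;a_t+\chi(p)Dv_k\operatorname{av}[k\cdot u\;a_t]\big),\qquad a_0=\chi^\circ(k)v_k\chi(p).$$

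On $L^2(S^2)$ the generator is $(1+Dv_k\operatorname{av})\,k\cdot u$. It is similar to a self-adjoint operator, with condition number $\prec1$. By Duhamel's formula, $a_t$ is therefore a symbol of size one for $0\le t\le R/h$.

The operator $X_t=X(a_t)$ is self-adjoint. By Proposition 2, and by (4.5) for the factor $1-\chi$, the remainder $\mathcal R_t=i[\mathcal H,X_t]-\partial_tX_t$ obeys

$$|\langle\xi,\mathcal R_t\eta\rangle|\prec h^{3+c_0}\|\xi\|_{(2)}\|\eta\|_{(\infty)}.\tag{7.2}$$

We may assume that $c_0\le1/2$. Moreover, (4.5) gives $\|(\phi^\circ-X_0)\Psi\|_-\prec h^{5/2}$. By (4.1), (6.1) and (7.2), it follows that

$$\|(\phi^\circ-X_0)\Psi\|\prec h^{9/4},\qquad\|(\alpha_t(X_0)-X_t)\Psi\|_-\prec h^{2+c_0}.\tag{7.3}$$

**The truncation.** Put $T=h^{1+c_0/3}$ and

$$P_t=(1+iX_t/T)^{-1},\qquad\Theta_t=X_tP_t,\qquad\Xi_t=X_t-\Theta_t.$$

Then $\|\Theta_t\|\le T$ and $\Xi_t^*\Xi_t=\operatorname{Re}(X_t\Xi_t)$. For every derivation $\delta$ we have $\delta\Theta_t=P_t(\delta X_t)P_t$.

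**Lemma 5.** *The quantity $h^{-2}\|\Xi_0\Psi\|$ is negligible.*

**Proof:** Take $m=\chi^\circ$ in the definition of $a_z$, and put

$$\tilde X=\frac1\pi\int_{hR^{-2n}\le|\tau|\le hR^{2n}}X(a_{i\tau})\,d\tau.$$

This operator is anti-self-adjoint, and its symbol has size one.

By (6.2), $\tilde X\Psi=j(\mathcal H)\phi^\circ\Psi+O(h^{2+c})$, where $j(\omega)=\pi^{-1}\int\omega(\omega^2+\tau^2)^{-1}d\tau$ over the same range. We have $0\le j\le1$, and $1-j\le CR^{-n}$ on $[hR^{-n},hR^n]$. Outside that interval we use part 2 of Proposition 3 and (6.1). With (7.3), we obtain

$$\|(\tilde X-X_0)\Psi\|\lesssim R^{3-n/2}h^2.$$

Consequently

$$\operatorname{Re}\langle[\Xi_0^*,\tilde X]\rangle\ge2\|\Xi_0\Psi\|^2-2\|\Xi_0\Psi\|\,\|(\tilde X-X_0)\Psi\|.$$

On the other hand, $[\Xi_0^*,\tilde X]=Y-P_0^*YP_0^*$, where $Y=[X_0,\tilde X]$ has norm $\prec h^4$. Its expectation is at most

$$2\|Y\|\,\|(1-P_0)\Psi\|\prec h^6/T\le h^{4+1/2}.$$

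Since $n$ is arbitrary, the claim follows. $\square$

**Lemma 6.** *Let $f$ be normalized, with momenta in a ball of radius $ChR$ centred in $\mathcal S$. Let $d=c(f)$, and let $d_t$ be its free evolution. Put $O=\phi^\circ d$ and $O_t=X_td_t$. Then*

$$h^{-2}\|(O-O_0)^\#\Psi\|\quad\text{and}\quad h^{-2}\|(\alpha_t(O)-O_t)^\#\Psi\|_-$$

*are negligible.*

**Proof:** The commutators of $d_t^\#$ with $\phi^\circ$, $X_t$ and $\Theta_t$ have norms $\prec h^3$. So the order of the factors is immaterial, and the first claim follows from (7.3).

Since $\mathcal H\Psi=0$,

$$\frac{\partial}{\partial t'}\,\alpha_{t'}(\Theta_{t-t'}d^\#_{t-t'})\Psi=e^{it'\mathcal H}\big(P\mathcal RP\,d^\#+i\Theta[V,d^\#]\big)\Psi,$$

where all operators in the bracket are taken at time $t-t'$. The second term has norm $\lesssim Th^2$, by Lemma 2.

For the first term we use (7.2), which requires three observations.

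- The anticommutator of $d^\#$ with an annihilator is $\prec h^{3/2}$, and it vanishes at depths above $ChR$. Hence $\|d^\#\Psi\|_{(\infty)}\prec1$.
- The commutator of $P^\#$ with an annihilator has norm $\prec h^3/T$, and it vanishes at depths above $C$.
- We have $\|[\rho_q,P^\#]\|\prec1/T$. By Plancherel, $\|[\nabla\phi_{\le\lambda_0},P^\#]\xi\|_2\prec h^5\|\xi\|/T$.

It follows that $\|P^\#\xi\|_{(r)}\prec(h/T)\|\xi\|_{(r)}$ for $r=2,\infty$. So the first term is $\prec(h/T)^2h^{3+c_0}$ in the norm $\|\cdot\|_-$. Integrating over $t'$ gives

$$\|\alpha_t(\Theta_0d^\#)\Psi-\Theta_td_t^\#\Psi\|_-\prec h^{2+c_0/3}.\tag{7.4}$$

The same holds with $d^\#$ replaced by $1$. Comparing that version with (7.3) and using Lemma 5, we see that $h^{-2}\|\Xi_t\Psi\|_-$ is negligible. Since

$$\|\Xi_t\Psi\|^2\le\|X_t\Psi\|_+\|\Xi_t\Psi\|_-,$$

so is $h^{-2}\|\Xi_t\Psi\|$. We may therefore remove both truncations in (7.4). $\square$

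**Proof of Proposition 5:** Cover $\mathcal S$ by $O(h^{-2})$ balls of radius $h$ centred in $\mathcal S$. For each ball, let $\psi_\theta$ be $\psi$ with a smooth cutoff to a concentric ball of radius $ChR$. For large $C$, and $p$ in the small ball, $F_p^\circ$ is the Fourier coefficient of $\phi^\circ\psi_\theta$.

Let $\psi_{\theta,t}$ be the free evolution of $\psi_\theta$, and let $O_{t,p}$ be the Fourier coefficient of $X_t(x)\psi_{\theta,t}(x)$. We have $\|\psi_\theta\|^2\prec h^3$, and each ball contains about $h^3\Omega$ momenta. So by Plancherel, the bounds of Lemma 6 hold for these coefficients in the mean square over $p$, as does $\|O^\#_{0,p}\Psi\|_+\prec h^2$.

We first replace $F_p^{\circ*}$ by $O_{0,p}^*$, using the norm estimate. We then replace $\alpha_t(F_p^\circ)$ by $O_{t,p}$, using the duality of $\|\cdot\|_+$ and $\|\cdot\|_-$. It remains to compute

$$\langle\{O_{t,p},O_{0,p}^*\}\rangle=\int e^{-ip\cdot x}\langle\{Xd,\,d'^*X'\}\rangle\,dx,$$

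where now $X=X_t(x)$, $X'=X_0(0)$, $d=\psi_{\theta,t}(x)$ and $d'=\psi_\theta(0)$. We use the identity

$$\{Xd,d'^*X'\}=\{d,d'^*\}XX'+d'^*[X',X]d+d'^*X[X',d]+[d'^*,X]dX'.$$

By summation by parts, $\|[X',d]\|$ and $\|[d'^*,X]\|$ are $\prec h^{9/2}(1+h|x|)^{-4}$. So the last two terms contribute $\prec h^5$ to the integral.

In the second term, Lemma 1 lets us replace $[X',X]$ by its expectation. The error in the integral is $\prec h^6$. What remains is

$$\int e^{-ip\cdot x}\big(\langle XX'\rangle\langle dd'^*\rangle+\langle X'X\rangle\langle d'^*d\rangle\big)dx.$$

Write this as a sum over the momentum $k$ carried by $X$, with the factors $1-n_{p-k}$ and $n_{p+k}$. By (7.3) and Cauchy–Schwarz in $k$, we may replace $X_0\Psi$ by $\phi^\circ\Psi$ and $X_t\Psi$ by $e^{it\mathcal H}\phi^\circ\Psi$. The error is $O(h^{4+c})$, and the result is $I_p(t)$. $\square$

## 8 Conclusion

We can now prove the main result.

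**Proof of Theorem 1:** Let $z=h\zeta$ with $\zeta\in\mathcal K$. For every $q$ we have $\operatorname{Av}_pv_{p-q}\lesssim h^2$. Hence

$$\operatorname{Av}_p|\Delta_p|\lesssim h^2\langle\mathcal N\rangle/\Omega\lesssim h^4.\tag{8.1}$$

Let $M_p^\circ$ be $M_p$ with $F_p^\circ$ in place of $F_p$. Proposition 4 and the bounds on $F_p$ and $F_p^\circ$ give

$$\operatorname{Av}_p|M_p(z)-M_p^\circ(z)|\lesssim h^3R^{-1/2}.$$

Next we write

$$M_p^\circ(z)=-i\int_0^\infty e^{izt}\langle\{\alpha_t(F_p^\circ),F_p^{\circ*}\}\rangle\,dt.$$

The times $t>R/h$ contribute $\lesssim h^3e^{-cR}$. For the other times we apply Proposition 5. We then replace $n_{p\pm k}$ by $1_{B_F}(p\pm k)$, which costs $\lesssim h^3\langle\mathcal N\rangle/|\mathcal S|\lesssim h^4$ on average. Thus, up to $o(h^3)$ in the mean, $M_p(z)$ equals

$$\int(\chi^\circ)^2\Big[\frac{1(e_{p-k}>0)}{z-e_{p-k}-\omega}+\frac{1(e_{p+k}\le0)}{z-e_{p+k}+\omega}\Big]d\nu.\tag{8.2}$$

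The integrand is bounded by $C/(h+\omega)$. By part 2 of Proposition 3, the region where $|k|/h\notin[\delta,1/\delta]$ contributes $O(\delta h^3)$.

On the remaining annulus, consider any sequence along which $e_p/h\to s$, $p\to u\in S^2$, and $\zeta$ converges. Then $e_{p\mp hk}/h\to s\mp k\cdot u$, and the planes $k\cdot u=\pm s$ are null sets for $\sigma$. By part 3 of Proposition 3 and the rotation invariance of $\sigma$, the expression (8.2) divided by $h^3$ converges to $\Sigma^{GW}(s,\zeta)$. By compactness, the convergence is uniform in $p\in\mathcal S$ and $\zeta\in\mathcal K$.

The functions involved are holomorphic in $\zeta$. Applying the above on a neighbourhood of $\mathcal K$ and using the mean value property, we obtain

$$\operatorname{Av}_p\,\sup_{\zeta\in\mathcal K}\big|h^{-3}M_p(h\zeta)-\Sigma^{GW}(e_p/h,\zeta)\big|\to0.\tag{8.3}$$

By (2.1),

$$\Sigma(p,z)-\Sigma_p^x=\frac{\Delta_p+M_p(z)}{1+(\Delta_p+M_p(z))/(z-E_p)}.$$

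For every $p$ we have $|\Delta_p|+|M_p(z)|\lesssim h^2$, so the denominator tends to $1$ uniformly. The first claim of the theorem follows from (8.1) and (8.3).

For the second claim, let $y=(\omega-E_p)/h$ and $d\mathfrak m_p=h^{-2}y^2\,dA_p$. Since $\Sigma_p^x=O(h^2)$, (8.3) says that the Stieltjes transform of $\mathfrak m_p$ approaches that of $m_{e_p/h}$, locally uniformly and in the mean.

By the continuity theorem for Stieltjes transforms, the integrals of $b(y)/(1+y^2)$ then converge in the mean, for every bounded continuous $b$. So do the integrals of $y/(1+y^2)$. The function

$$\tilde f(y)=\frac{f(y)-f(0)-yf'(0)}{y^2}$$

is a linear combination of functions of these two types, and

$$\int f(y)\,dA_p=f(0)+f'(0)\frac{\Delta_p}h+h^2\int\tilde f\,d\mathfrak m_p.$$

Together with (8.1), this proves (3.1). $\square$
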